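\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\sm}{\sqrt\mu}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\renewcommand{\div}{\operatorname{div}}

\title[Type I singularities in the Landau equation]{Self-similar solutions and Type I singularities in the Landau equation with very hard potentials}
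\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct exactly self-similar blowup solutions of the three-dimensional inhomogeneous Landau equation, for an infinite set of exponents $\gamma\in(\sqrt3,2)$ that accumulates at $\sqrt3$. Transport and collisions stay in balance up to the singular time, and the profile is not a local Maxwellian. These singularities also form from smooth positive data that equal a global Maxwellian outside a spatial ball. The density and temperature of the resulting solutions blow up, although the distribution function stays uniformly H\"older continuous. The optimal H\"older exponent is proportional, to leading order, to the heat conductivity. The implosions known before for the Landau and Boltzmann equations are of Type II, have Maxwellian profiles, and lose every H\"older bound.
\end{abstract}

\maketitle

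\section{Introduction}

This paper concerns the Landau equation
\begin{equation}\label{eq:landau}
\pa_tf+v\cdot\na_xf=Q(f,f),\qquad x,v\in\R^3,
\end{equation}
with collision operator
\[
Q(f,g)=\div_v\big(A[f]\na_vg-g\div_vA[f]\big),\qquad A[f]=\Phi*_vf,\qquad \Phi(z)=|z|^{\gamma}\big(|z|^2\mathrm{Id}-z\otimes z\big).
\]
A constant in front of $Q$ can be removed by multiplying $f$ by a constant.

Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} proved that \eqref{eq:landau} develops singularities from smooth data when $\gamma\in(\sqrt3,2]$. Their singularities are of Type II. The collision frequency grows faster than the inverse of the remaining time, so the local Knudsen number tends to zero. The rescaled solution converges to a local Maxwellian whose fields solve the Euler equations, and this limit does not solve \eqref{eq:landau}.

The other natural scenario is a Type I singularity, in which both sides of \eqref{eq:landau} have the same size. Its model is a solution that is invariant under a scaling symmetry of the equation, the kinetic analogue of Leray's self-similar solution. In \cite[Section 1.2.1]{BCGJVY} it is suggested, with the Coulomb case in mind, to look for a Type I profile equal to a local Maxwellian plus a small correction that does not decay in time. We construct profiles of this form for very hard potentials.

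\subsection{Main results}
For exponents $\delta,\chi$ and a parameter $\e>0$, we use the notation
\begin{equation}\label{eq:ansatz}
r=1+\delta,\qquad L=(1-t)^{1/r},\qquad f(t,x,v)=\frac{L^{\chi}}{r\e}\,F\Big(\frac{x}{rL},\,L^{\delta}v\Big).
\end{equation}
This scaling is a symmetry of \eqref{eq:landau} exactly when
\begin{equation}\label{eq:typeI}
(\gamma+2)\,\delta=1+\chi .
\end{equation}
The constant $\kappa_\gamma>0$ below is the heat conductivity of the unit Maxwellian, defined in \eqref{eq:kappa}.

\begin{theorem}[Self-similar solutions]\label{thm:profile}
There are numbers $\delta_N<2-\sqrt3$, indexed by the large odd integers $N$ and converging to $2-\sqrt3$, with the following property. Fix $N$ and an integer $n\ge2$. For every sufficiently small $\e>0$ there are $\delta,\chi>0$ and $\gamma\in(\sqrt3,2)$ satisfying \eqref{eq:typeI}, and a strictly positive $F\in C^n(\R^6)$, such that \eqref{eq:ansatz} solves \eqref{eq:landau} for all $t<1$. Moreover:
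\begin{enumerate}[\upshape(a)]
\item Exponents: as $\e\to0$,
\begin{equation}\label{eq:chi}
\delta\to\delta_N,\qquad \gamma\to\frac1{\delta_N}-2,\qquad \chi=\frac65\,\delta\kappa_\gamma\,\e+O(\e^{3/2}).
\end{equation}
\item Profile: $F$ is not a local Maxwellian, $\int F\,dV\asymp\ang X^{\chi-3\delta}$, and
\[
|\pa_X^\alpha\pa_V^\beta F|\le C_\e\ang X^{\chi-|\alpha|+\delta|\beta|}\exp\big(-c\ang X^{2\delta}|V|^2\big),\qquad |\alpha|+|\beta|\le n .
\]
\end{enumerate}
\end{theorem}

These solutions grow like $|x|^\chi$ at spatial infinity. The second theorem shows that the singularity does not depend on this far field.

\begin{theorem}[Type I blowup from localized data]\label{thm:local}
For sufficiently small $\e$, the exponents and profile in Theorem \ref{thm:profile} can be chosen so that the following holds. There is $f_{\rm in}\in C^\infty(\R^6)$, equal to a global Maxwellian for large $|x|$ and satisfying $0<f_{\rm in}\le Ce^{-c|v|^2}$, and a positive classical solution $f$ of \eqref{eq:landau} on $[0,1)$ with $f(0)=f_{\rm in}$, such that:
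\begin{enumerate}[\upshape(a)]
\item Convergence: as $t\to1^-$, locally uniformly in $(X,V)$,
\[
r\e L^{-\chi}f(t,rLX,L^{-\delta}V)\to F(X,V).
\]
\item Implosion at the Type I rate: as $t\to1^-$, the density and the temperature at $x=0$ are comparable to $L^{\chi-3\delta}$ and $L^{-2\delta}$, and both tend to infinity. The collision frequency satisfies
\[
\sup_x\int|v|^\gamma f(t,x,v)\,dv\asymp\frac1{1-t}.
\]
\item Regularity: $\sup_{t<1}\|f(t)\|_{C^{\chi}(\R^6)}<\infty$, while $\|f(t)\|_{C^\alpha(\R^6)}\to\infty$ for every $\alpha\in(\chi,1)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Range of $\gamma$]
The exponents that we obtain form an infinite set accumulating at $\sqrt3$. They are determined by a nonlinear eigenvalue problem, so we cannot prescribe $\gamma$, and we do not prove that they fill an interval. We do not lower the threshold $\sqrt3$. In particular, the results say nothing about blowup in the physical range $\gamma\in[-3,1]$.
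\end{remark}

\begin{remark}[Origin of $\chi$]
A smooth Euler profile with positive density and temperature has $\chi=0$, because the fluid particle at the origin keeps its entropy. In the profiles that we perturb, the temperature has a local minimum at the origin. Heat therefore flows toward the center, and at a fixed Knudsen number the entropy there gains the same amount each time $L$ is halved. This produces the exponent in \eqref{eq:chi}. One consequence is that $\sup_vf(t,0,v)\to0$ while the density at the origin diverges.
\end{remark}

\begin{remark}[H\"older bounds do not prevent blowup]
The solutions of \cite{BCGJVY} show that a bound on $\|f\|_{L^\infty}$ is not a continuation criterion for very hard potentials. They leave open whether a H\"older bound is one. Theorem \ref{thm:local}(c) shows that a bound in $C^\chi$ is not.
\end{remark}

\subsection{Related work}

\subsubsection{Regularity and singularities for the Landau and Boltzmann equations}
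The homogeneous Landau equation has global smooth solutions, by Desvillettes and Villani \cite{DV} for hard potentials and by Guillen and Silvestre \cite{GS} down to the Coulomb case. Guo \cite{Guo} treated inhomogeneous data near a global Maxwellian, and we use his functional setting. After \cite{BCGJVY}, Type II implosions for very hard potentials were constructed for the Boltzmann equation with cutoff \cite{JSWZZ} and without cutoff \cite{noncutoff}. Golding, Henderson and Silvestre \cite{GHS} showed that the known smooth isentropic Euler implosions cannot be lifted in this way when $\gamma<\sqrt3$.

\subsubsection{Self-similar solutions}
For the incompressible Navier--Stokes equations, backward self-similar solutions were excluded in \cite{NRS,Tsai}. Germain, Iwabuchi and L\'eger \cite{GIL} excluded radial ones for the compressible equations under smallness or finite energy conditions. Bedrossian, Gualdani and Snelson \cite{BGS} excluded approximately self-similar Type I singularities of the Landau equation with very soft potentials, under decay assumptions on the profile. Chen \cite{Chen} obtained nearly self-similar blowup for a modified homogeneous Landau equation. Forward self-similar solutions of the inhomogeneous Boltzmann equation were constructed in \cite{NYY}. We know of no earlier backward self-similar solution of \eqref{eq:landau} with a point singularity.

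\subsubsection{Euler implosions and hydrodynamic limits}
Smooth imploding Euler profiles were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG}. We use the monatomic profiles of Shao, Wang, Wei and Zhang \cite{SWWZ}, whose construction includes the numerical evaluation of one constant.

Several of our tools are also taken from earlier work. The damping of high derivatives by a repulsive profile comes from \cite{MRRS,BCG,CGSS}, and weighted forms of it appear in \cite{CCSV,BCGJVY}. The normalized velocity and the far-field cutoff are those of \cite{BCGJVY}; see also \cite{JSWZZ}. Subtracting a Chapman--Enskog corrector to obtain a semilinear remainder equation goes back to Caflisch \cite{Caflisch}.

\subsection*{Organization}
Section \ref{sec:setup} derives the profile equation and outlines the proof. Section \ref{sec:euler} studies the Euler profile, and Section \ref{sec:linear} the linearized kinetic operator. Theorems \ref{thm:profile} and \ref{thm:local} are proved in Sections \ref{sec:profile} and \ref{sec:local}. The appendix treats positivity and pointwise bounds.

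\section{Self-similar ansatz and outline of the proof}\label{sec:setup}

\subsection{The profile equation}
Under \eqref{eq:typeI}, the function \eqref{eq:ansatz} solves \eqref{eq:landau} if and only if
\begin{equation}\label{eq:F}
(X+V)\cdot\na_XF-\delta V\cdot\na_VF-\chi F=\e^{-1}Q(F,F).
\end{equation}
If $F$ also depends on $s=-\log L$, one adds $\pa_sF$ to the left side. We treat $(\delta,\chi)$ as parameters and always define $\gamma$ by \eqref{eq:typeI}. All functions of $(X,V)$ are invariant under the simultaneous action of $O(3)$.

Let $\mu$ be the standard Gaussian. Given radial fields $a>0$, $\theta>0$ and $U$, write
\begin{equation}\label{eq:k}
F=a(X)\,\sqrt{\mu(\xi)}\,k(X,\xi),\qquad \xi=\frac{V-U(X)}{\theta(X)},\qquad b=X+U,\qquad \nu=a\theta^{\gamma+3}.
\end{equation}
From now on $\na$ is the gradient in $X$ at fixed $\xi$. Equation \eqref{eq:F} becomes
\begin{equation}\label{eq:keq}
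\cT k=\frac\nu\e\,\Gamma(k,k),\qquad \cT=(b+\theta\xi)\cdot\na+\cB,\qquad \Gamma(g,h)=\mu^{-1/2}Q(\sm g,\sm h),
\end{equation}
where
\begin{equation}\label{eq:B}
\begin{aligned}
\cB k&=H\cdot\big(\na_\xi-\tfrac12\xi\big)k+\big((b+\theta\xi)\cdot\na\log a-\chi\big)k,\\
H&=-\theta^{-1}(\delta U+b\cdot\na U)-\xi\cdot\na U-(\delta+b\cdot\na\log\theta)\xi-(\xi\cdot\na\theta)\xi .
\end{aligned}
\end{equation}
The local Maxwellian is $k=\sm$. Define the residuals of the isentropic Euler equations,
\[
E_U=\delta U+b\cdot\na U+5\theta\na\theta,\qquad E_\theta=\delta\theta+b\cdot\na\theta+\tfrac13\theta\div U,
\]
and the Burnett functions $\mathsf A=(\xi\otimes\xi-\frac13|\xi|^2\mathrm{Id})\sm$ and $\mathsf B=(|\xi|^2-5)\xi\sm$. Then \eqref{eq:B} gives
\begin{equation}\label{eq:Tmu}
\cT\sm=\Big[b\cdot\na\log a-\chi+\Big(\frac{E_U}\theta+\theta\na\log a\Big)\cdot\xi+\frac{E_\theta}\theta|\xi|^2\Big]\sm+\na U:\mathsf A+\na\theta\cdot\mathsf B .
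\end{equation}

\subsection{The collision operator}
We write $\ang{\cdot,\cdot}$ and $|\cdot|_2$ for the inner product and norm of $L^2_\xi$. Let $P$ be the orthogonal projection onto the span of $\sm,\xi\sm,|\xi|^2\sm$, and let $h^\perp=h-Ph$. Put
\[
\sL h=-\Gamma(\sm,h)-\Gamma(h,\sm),\qquad |h|_\sigma^2=\int A[\mu]\na_\xi h\cdot\na_\xi h+\ang\xi^{\gamma+2}h^2\,d\xi .
\]
The corresponding Hilbert space is $H_\sigma$. The operator $\sL$ is symmetric, its kernel is the range of $P$, and $P\Gamma(h,h)=0$.

\begin{lemma}\label{lem:coll}
Uniformly for $\gamma\in[1,2]$, we have $A[\mu]\gtrsim\ang\xi^\gamma\mathrm{Id}$, $\pm A[\sm g]\lesssim|g|_2A[\mu]$, and
\begin{align}
|\ang{\Gamma(g,h),k}|&\lesssim|g|_2|h|_\sigma|k|_\sigma,\label{eq:tri}\\
-\ang{\Gamma(\sm,h),h}&\ge C^{-1}|h|_\sigma^2-C|h|^2_{L^2(|\xi|\le C)},\label{eq:diff}\\
\ang{\sL h,h}&\gtrsim|h^\perp|_\sigma^2.\label{eq:gap}
\end{align}
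\end{lemma}

\begin{proof}
See \cite{Guo} and \cite[Section 5]{BCGJVY}. All the bounds except \eqref{eq:gap} follow from pointwise estimates of convolutions with $\Phi$, which are uniform in $\gamma$. Suppose that \eqref{eq:gap} fails along $\gamma_i\to\gamma$, with $Ph_i=0$ and $|h_i|_\sigma=1$. A subsequence converges in $L^2$, and the limit $h$ is nonzero by \eqref{eq:tri} and \eqref{eq:diff}. By lower semicontinuity of the Dirichlet form, $\sL h=0$. This contradicts $Ph=0$.
\end{proof}

In particular $\sL^{-1}\mathsf A$ and $\sL^{-1}\mathsf B$ are bounded in $H_\sigma$, and the heat conductivity
\begin{equation}\label{eq:kappa}
\kappa_\gamma=\tfrac14\ang{\mathsf B_1,\sL^{-1}\mathsf B_1}
\end{equation}
is bounded above and below.

All our energy identities are justified by the following fact. If $k\in L^2_{\rm loc}(H_\sigma)$ and $(b+\theta\xi)\cdot\na k\in L^2_{\rm loc}(H_\sigma^*)$, then
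\begin{equation}\label{eq:fried}
\div\ang{(b+\theta\xi)\tilde k,\tilde k}=2\ang{(b+\theta\xi)\cdot\na k,\tilde k}\qquad\text{for }\tilde k=k\text{ and for }\tilde k=\min(k,0).
\end{equation}
To see this, mollify in $X$. By Friedrichs' lemma the commutator tends to zero in $L^2_{\rm loc}(L^2_\xi)$, since $|\ang\xi k|_2\lesssim|k|_\sigma$. The same holds when $\pa_s$ is added to the transport operator.

\subsection{Functional spaces}
Put $\omega=\ang X^{-r}$. We write $g\in S^{-r}$ if $|\na^jg|\lesssim_j\omega\ang X^{-j}$ for all $j$. Let
\[
|h|_\e^2=|Ph|_2^2+\e^{-1}|h^\perp|_\sigma^2,
\]
and let $|\cdot|_{\e*}$ and $|\cdot|_{\sigma*}$ be the dual norms. Then $|h|_\sigma\lesssim|h|_\e$ and $|S|_{\e*}\lesssim|S|_{\sigma*}$. If $PS=0$, then $|S|_{\e*}\le\sqrt\e\,|S|_{\sigma*}$.

For a large integer $m$ and any of these norms $|\cdot|_\bullet$, set
\[
e_\bullet(h)=\sum_{j\le m}\ang X^{2j-3}|\na^jh|_\bullet^2,\qquad \mathcal O_R=\{R\le\ang X\le2R\}.
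\]
We use the norms
\[
\|h\|_\cX^2=\int\omega\,e_\e(h)\,dX,\qquad \|S\|_\cY^2=\int\omega^{-1}e_{\e*}(S)\,dX,\qquad \|h\|_\infty^2=\sup_{R\ge1}\int_{\mathcal O_R}e_2(h)\,dX .
\]
Sobolev embedding on rescaled annuli gives $|\na^jh(X)|_2\lesssim\ang X^{-j}\|h\|_\infty$ for $j\le m-2$. The last norm allows $h$ to have a nonzero limit at infinity. This is needed because the correction to the Maxwellian is carried into the far field, where collisions are too slow to remove it.

\subsection{Steps of the proof}
In a Type II construction the viscous error decays exponentially in $s$, and one adjusts the initial data to remove unstable directions. Here the error is independent of $s$. It must lie exactly in the range of the linearized operator, and only the exponents are available to arrange this.

\subsubsection*{Step 1. The two obstructions}
The linearized Euler operator has one solvability condition at the origin, from the entropy equation. It has a second one at the sonic sphere, from smoothness. We represent them by two functions $Y_1,Y_2$ with compact support in $X$.

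\subsubsection*{Step 2. A uniform inverse}
We prove that the linearized kinetic operator is Fredholm of index zero. After adjoining $Y_1,Y_2$ and two normalizations, it is invertible uniformly as $\e\to0$.

\subsubsection*{Step 3. Selection of the exponents}
We solve \eqref{eq:F} modulo $Y_1,Y_2$ by contraction. We then choose $(\delta,\chi)$ so that both coefficients vanish. This uses only a change of sign of the Euler matching function, so we do not need the Euler exponent to be a simple zero.

\subsubsection*{Step 4. Localization}
We cut off the far field and correct the error by a time-dependent version of the linear estimate.

\subsection{Notation}
The parameters are fixed in the order $N$, $m$, a small interval $J$ around $\delta_N$, $\e$, and the cutoff radius $R_0$. Implicit constants may depend on $N$ and $m$. Unless indicated, they do not depend on $\delta\in J$, on small $\chi\ge0$, on $\e$, or on $R_0$.

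\section{Properties of the Euler profile}\label{sec:euler}

\subsection{The smooth implosions}
Let $c=\sqrt{5/3}\,\theta$ be the sound speed. In this section only, $x=\log|X|$. Write $U=-w(x)X$, $c=|X|\sigma(x)$ and $y=(w,\sigma)$. The system $E_U=E_\theta=0$ becomes
\begin{equation}\label{eq:ode}
\Delta(y)\,y'=-\cD(y),
\end{equation}
where $\Delta=(w-1)^2-\sigma^2$ and
\[
\cD=\Big(w(w-1)(w-r)-3(w-\delta)\sigma^2,\ \tfrac\sigma3\big(5w^2-(6+2r)w+3r-3\sigma^2\big)\Big).
\]
For $1<r<3-\sqrt3$, the sonic point $y_*=(w_*,1-w_*)$, with $2w_*=r-\sqrt{r^2-6r+6}$, is a node of $\cD$. The ratio $\mathsf R(r)>1$ of its fast to its slow eigenvalue increases to infinity as $r\uparrow3-\sqrt3$. When $\mathsf R\notin\mathbb Z$, there is a unique analytic invariant curve through $y_*$ tangent to the slow direction. We call it the \emph{analytic curve}. The \emph{inner orbit} is the orbit of the solution that is smooth at $X=0$.

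\begin{proposition}[Shao--Wang--Wei--Zhang \cite{SWWZ}]\label{prop:SWWZ}
Let $N$ be a sufficiently large odd integer and $I_N=\{r:N<\mathsf R(r)<N+1\}$. For $r\in I_N$ the inner orbit ends at $y_*$, tangent to the slow direction. Moreover:
\begin{enumerate}[\upshape(i)]
\item The inner orbit lies strictly on one side of the analytic curve for some $r\in I_N$, and strictly on the other side for some other $r\in I_N$.
\item If it lies on the analytic curve, its continuation along that curve is a smooth radial solution of $E_U=E_\theta=0$ on $\R^3$. This solution satisfies $y\to0$ at infinity, $c\gtrsim\ang X^{-\delta}$, and, for some $\eta_0>0$,
\begin{equation}\label{eq:rep}
\na b\ge(|\na c|+\eta_0)\,\mathrm{Id}.
\end{equation}
\end{enumerate}
\end{proposition}

This is the main existence theorem of \cite{SWWZ}, in the form in which it is proved there. Part (i) is the input to their intermediate value argument. Part (ii) collects the extension and repulsivity steps that follow the matching. Inequality \eqref{eq:rep} combines their radial and angular repulsivity conditions. It implies that $b\cdot X>0$ for $X\ne0$, and that $\Delta$ has exactly one zero $x_*$ along the solution, which is simple.

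We use two classical facts about holomorphic equations with a parameter \cite{Hille,IY}. First, suppose that $\mathsf f(0,0)=0$ and that no eigenvalue of $\pa_u\mathsf f(0,0)$ is a positive integer. Then $Zu_Z=\mathsf f(Z,u)$ has a unique holomorphic solution with $u(0)=0$. Second, a nonresonant node can be linearized analytically. In both cases the dependence on the parameter is holomorphic.

\begin{lemma}\label{lem:family}
There are $\delta_N$ with $1+\delta_N\in I_N$, a closed interval $J$ centered at $\delta_N$, a continuous function $G$ on $J$, and smooth radial fields $(U,\theta)$ depending continuously on $\delta\in J$ in $C^\infty_{\rm loc}$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item $G$ vanishes only at $\delta_N$, and changes sign there.
\item $U=-\delta X+O(|X|^3)$ and $\theta=1+\frac\delta{10}|X|^2+O(|X|^4)$ at the origin.
\item For large $|X|$, the function $|X|^ry$ is an analytic function of $|X|^{-r}$, uniformly in $\delta$. Also $\theta\asymp\ang X^{-\delta}$, and \eqref{eq:rep} holds.
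\item $E_U=E_\theta=0$ outside a fixed compact interval of $\{x<x_*\}$. On that interval,
\[
y'+\cD(y)/\Delta(y)=G(\delta)\phi_\delta,
\]
where $\phi_\delta\in C_c^\infty$ is continuous in $\delta$ and $\phi_{\delta_N}=\zeta'\eta_1$. Here $\zeta$ is a smooth step from $0$ to $1$, and $\eta_1$ is a solution of the linearization of \eqref{eq:ode} with $\det(y',\eta_1)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $Z=|X|^2$, with $D=Z\pa_Z$, the Euler equations read
\begin{equation}\label{eq:center}
10\theta D\theta-2Z(1-w)Dw=Zw(r-w),\qquad 2(1-w)D\theta-\tfrac23\theta Dw=\theta(w-\delta).
\end{equation}
Near $(Z,w,\theta)=(0,\delta,1)$ we can solve for $D(w,\theta)$. The linear part has eigenvalues $-\frac32$ and $0$. Hence the inner solution $y_{\rm in}$ with $\theta(0)=1$ is analytic in $Z$ and $\delta$, and \eqref{eq:center} gives (b).

The analytic curve also depends analytically on $r\in I_N$, because the node is nonresonant. So the signed distance $G$ between the two curves, measured on a transversal segment near $y_*$, is locally an analytic function of $\delta$. By Proposition \ref{prop:SWWZ}(i) and the connectedness of $I_N$, its zeros are isolated and it changes sign at one of them. We call this zero $\delta_N$.

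For $\delta$ near $\delta_N$, the function $\Delta$ vanishes simply at $y_*$ along the analytic curve. Thus \eqref{eq:ode} defines a solution $y_{\rm out}$ that passes analytically through $y_*$. Translate it in $x$ so that it meets the transversal at the same $x$ as $y_{\rm in}$. At $y=0$ the equation is $y'=-ry+O(|y|^2)$, which is a nonresonant sink. So $y_{\rm out}\to0$ for all $\delta$ near $\delta_N$, and it is an analytic function of $e^{-rx}$ there.

Set $y=y_{\rm in}+\zeta(y_{\rm out}-y_{\rm in})$, with the step $\zeta$ located near the transversal. The lower bound for $\theta$ and \eqref{eq:rep} persist by continuity, with a smaller $\eta_0$. This proves (c). On the transition interval, $y_{\rm out}-y_{\rm in}$ equals $G(\delta)$ times an average of the derivative of the flow in the transversal direction. This average is continuous in $\delta$, and we call its value at $\delta_N$ $\eta_1$. The residual of $y$ is $\zeta'(y_{\rm out}-y_{\rm in})+O(G^2)$ in every $C^j$. This proves (d).
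\end{proof}

In \eqref{eq:k} we now take these fields and $a=\ang X^\chi$. By Lemma \ref{lem:family}(c), \eqref{eq:typeI} and $r<2$,
\begin{equation}\label{eq:symbols}
\nu\asymp\omega,\qquad \nu,\ \na U,\ \na\theta,\ X\cdot\na(\nu^{-1}\na U),\ X\cdot\na(\nu^{-1}\na\theta)\in S^{-r}.
\end{equation}
The coefficients of the polynomials in $\xi$ in \eqref{eq:B} also belong to $S^{-r}$. Since $H$ is quadratic in $\xi$ and $\gamma\ge1$,
\begin{equation}\label{eq:Bbound}
|\ang{(\na^j\cB)h,k}|\lesssim\omega\ang X^{-j}\int\big(\ang\xi^2|\na_\xi h|+\ang\xi^3|h|\big)|k|\,d\xi\lesssim\omega\ang X^{-j}|h|_\sigma|k|_\sigma .
\end{equation}
Formula \eqref{eq:Tmu} takes the form
\begin{equation}\label{eq:source}
\cT\sm=G(\delta)Y_2+\chi\Psi+\na U:\mathsf A+\na\theta\cdot\mathsf B,\qquad \Psi=\Big(\frac{(b+\theta\xi)\cdot X}{\ang X^2}-1\Big)\sm .
\end{equation}
Here $Y_2$ is the combination of $\xi\sm$ and $|\xi|^2\sm$ that corresponds to $\phi_\delta$. The coefficients of $\Psi$ are in $S^{-r}$. We also put $Y_1=\zeta_0(X)\sm$, where $\zeta_0\in C_c^\infty$ is radial and $\zeta_0(0)=1$.

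\subsection{Linearized Euler equations}
Let $\cT_0$ be the operator $\cT$ at $(\delta,\chi)=(\delta_N,0)$.

\begin{lemma}\label{lem:kernel}
Let $m\ge N+3$. If $W=PW\in H^m_{\rm loc}$ satisfies $W(0)=0$ and
\[
P\cT_0W+z_1Y_1+z_2Y_2=0,
\]
then $W=0$ and $z_1=z_2=0$.
\end{lemma}

\begin{proof}
Write $W=(\dot a+\dot U\cdot\xi/\theta+\dot\theta|\xi|^2/\theta)\sm$. Then $\sm W$ is the variation of the Maxwellian under the variation $(\dot a,\dot U,\dot\theta)$ of its fields. We differentiate the mass, momentum and energy moments of \eqref{eq:Tmu}. The bracket vanishes at the profile, so
\[
P\cT_0W=\Big[b\cdot\na\dot a+\Big(\frac{\dot E_U}\theta+\theta\na\dot a\Big)\cdot\xi+\frac{\dot E_\theta}\theta|\xi|^2\Big]\sm .
\]
Thus $b\cdot\na\dot a+z_1\zeta_0=0$. Evaluation at the origin gives $z_1=0$. Since $b\cdot X>0$, we then get $\dot a\equiv\dot a(0)=0$.

Let $M(x)$ be the Jacobian of $-\cD/\Delta$ along the profile. The variation $\eta$ of $y$ solves
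\[
\eta'=M\eta-z_2\zeta'\eta_1\qquad(x\ne x_*).
\]
Near $Z=0$, the linearization of \eqref{eq:center} has an analytic solution with $\dot\theta(0)=1$, and its Wronskian is comparable to $Z^{-3/2}$. So every bounded solution is a multiple of the analytic one. Our solution is bounded and has $\dot\theta(0)=0$, so it vanishes near the origin. Therefore $\eta=-z_2\zeta\eta_1$ for $x<x_*$.

Let $\lambda_s,\lambda_f$ be the slow and fast eigenvalues of $\cD$ at $y_*$. Differentiating \eqref{eq:ode} at $x_*$ gives $y'(x_*)\neq0$ and $\Delta'(x_*)=-\lambda_s$, where $\Delta'$ is the derivative along the profile. Hence
\[
\operatorname{tr}M=-\frac{\div\cD}\Delta-\frac{\Delta'}\Delta=\frac{(\lambda_s+\lambda_f)/\lambda_s-1}{x-x_*}+O(1)=\frac{\mathsf R}{x-x_*}+O(1).
\]
On each side of $x_*$, the Wronskian $\det(y',\eta)$ is therefore a constant times $|x-x_*|^{\mathsf R}(1+o(1))$. It is also of class $C^{N+1}$, and $N<\mathsf R<N+1$. Both constants must vanish. On the left this gives $z_2=0$ and $\eta=0$. On the right, $\eta$ is a constant multiple of $y'$, and it vanishes by continuity at $x_*$.
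\end{proof}

\section{Linear estimates}\label{sec:linear}

We study the operator $\cA=\cT+\e^{-1}\nu\sL$ on the Banach space $\{h\in\cX:\cA h\in\cY\}$, equipped with the graph norm.

\subsection{Weighted coercivity estimates}

\begin{lemma}\label{lem:energy}
There are $R_*$ and $\lambda_0$ such that the following holds if $m$ is large and $\e$ is small. Let $0\le\lambda\le\lambda_0$, $h\in\cX$ and $(\cA+\lambda\omega P)h=S\in\cY$. Then
\begin{equation}\label{eq:garding}
\|h\|_\cX+\|h\|_\infty\lesssim\|S\|_\cY+\|Ph\|_{H^{m-1}(B_{R_*})} .
\end{equation}
For $\lambda=\lambda_0$ the last term can be omitted.
\end{lemma}

\begin{proof}
\emph{The weights.} Choose $C_1$ such that $|b|+c\le(1+C_1\omega)\ang X$ and $\na b-|\na c|\,\mathrm{Id}\ge(1-C_1\omega)\mathrm{Id}$. Put $\varphi=(K_1+\ang X^r)^{1/r}$. If $K_1$ is large, there is $c_0>0$ such that
\begin{equation}\label{eq:phi}
(|b|+c)|\na\log\varphi|\le\frac{1+C_1\omega}{1+K_1\omega}\le\max(\eta_0,1-C_1\omega)-c_0\omega .
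\end{equation}
Indeed, where $\omega\le1/(2C_1+2)$ the fraction is at most $1-(C_1+1)\omega$, and elsewhere it is at most $\eta_0/2$. With a second constant $K_2$, let
\[
w_j=\varphi^{2j}\ang X^{-3}e^{K_2\omega}\asymp\ang X^{2j-3},\qquad [h]_j^2=\int w_j\omega|\na^jh|_\e^2\,dX.
\]

\emph{The quadratic form.} Apply $\na^j$ to the equation, for $j\le m$, and pair with $\psi w_j\na^jh$. Here $\psi=\psi_1(X/R)$, where $\psi_1\in C_c^\infty$ is radially nonincreasing, equals $1$ near the origin, and has nonzero gradient on $\frac12\le|X|\le2$. By \eqref{eq:fried}, the terms of order $j$ that come from $\cT$ and contain no derivative of $\psi$ are $\int\psi w_j\mathcal Q_j(h)$, where
\begin{align*}
\mathcal Q_j(h)={}&-\frac1{2w_j}\big\langle\div\big(w_j(b+\theta\xi)\big)\na^jh,\na^jh\big\rangle+\ang{\cB\na^jh,\na^jh}\\
&+j\sum_{i,l}\big\langle(\pa_ib_l+\xi_l\pa_i\theta)\pa_l\na^{j-1}h,\pa_i\na^{j-1}h\big\rangle .
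\end{align*}
Since $\div(w_jX)=(2j+O(\omega))w_j$, the contributions of the field $X$ cancel up to $O(\omega)$. So the bilinear form behind $\mathcal Q_j$ is bounded on $H_\sigma$ by $C_j\omega$, and
\begin{equation}\label{eq:cross}
|\mathcal Q_j(h)-\mathcal Q_j(Ph)|\le C_j\sqrt\e\,\omega|\na^jh|_\e^2 .
\end{equation}
The remaining commutators contain fewer than $j$ derivatives of $h$. By \eqref{eq:symbols}, \eqref{eq:Bbound} and the bound $\e^{-1}|\ang{\sL h,k}|\lesssim|h|_\e|k|_\e$, they contribute $O([h]_j\sum_{i<j}[h]_i)$.

To estimate $\mathcal Q_j(Ph)$, use the orthonormal basis
\[
|\xi|^2\sm/\sqrt{15},\qquad \xi_l\sm,\qquad (5-|\xi|^2)\sm/\sqrt{10},
\]
and call the first four coordinates $\pi$ and $u_l$. In this basis $P\theta\xi_lP$ exchanges $\pi$ and $u_l$ with a factor $c$, and annihilates the other coordinates. For each component of $\na^{j-1}Ph$, the term of the double sum that contains $\na\theta$ is
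\[
\pa_ic\,(\pa_l\pi\,\pa_iu_l+\pa_i\pi\,\pa_lu_l)=2\,\pa_ic\,\pa_l\pi\,\pa_iu_l+\pa_ic\,\big[\pa_i(\pi\pa_lu_l)-\pa_l(\pi\pa_iu_l)\big].
\]
The first term on the right is bounded in absolute value by $|\na c|(|\na\pi|^2+|\na u|^2)$. The second contributes $O([h]_j[h]_{j-1})$ after an integration by parts.

Apart from this error, \eqref{eq:rep} and \eqref{eq:phi} show that the terms of $\mathcal Q_j(Ph)$ proportional to $j$ are at least $c_0j\omega|\na^jPh|_2^2$. The other terms are at least
\[
\Big(\frac{rK_2}2\,\frac{b\cdot X-c|X|}{\ang X^2}-C\Big)\omega|\na^jPh|_2^2,
\]
where $C$ is independent of $j$ and $K_2$. We fix $K_2$ and $R_*$ so that the factor in parentheses is at least $2$ outside $B_{R_*}$.

Combining these bounds with \eqref{eq:gap} and \eqref{eq:cross}, we find for small $\e$
\begin{equation}\label{eq:Ej}
\begin{aligned}
\frac12\int w_j|X\cdot\na\psi||\na^jh|_2^2&+\int\psi w_j\omega\Big(\frac{|\na^jh^\perp|_\sigma^2}{C\e}+(\lambda+q_j)|\na^jPh|_2^2\Big)\\
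&\le\int\psi w_j\ang{\na^jS,\na^jh}+C[h]_j\sum_{i<j}[h]_i+C\int_{\operatorname{supp}\na\psi}w_j\omega|\na^jh|_\sigma^2 .
\end{aligned}
\end{equation}
Here $q_j=1+c_0j-C_*\mathbf 1_{B_{R_*}}$, and $C_*$ is independent of $j$.

\emph{Conclusion.} Let $R\to\infty$. The last integral tends to zero, since $h\in\cX$. For $j<m$ we move the term with $C_*$ to the right side. For $j=m$ we have $q_m\ge1$ once $c_0m\ge C_*$. Induction on $j$ gives the bound for $\|h\|_\cX$. With $\lambda_0=C_*$ we have $\lambda_0+q_j\ge1$ for every $j$, and no local term is needed. Finally, for finite $R$ the first term of \eqref{eq:Ej} gives $\|h\|_\infty\lesssim\|h\|_\cX+\|S\|_\cY$.
\end{proof}

\subsection{A uniform inverse}

\begin{proposition}\label{prop:inverse}
Let $m$ be large, and let $|J|$, $\chi$ and $\e$ be small. For every $S\in\cY$ there are unique $h\in\cX$ and $z\in\R^2$ such that
\begin{equation}\label{eq:aug}
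\cA h+z_1Y_1+z_2Y_2=S,\qquad Ph(0)=0 .
\end{equation}
They satisfy $\|h\|_\cX+\|h\|_\infty+|z|\lesssim\|S\|_\cY$.
\end{proposition}

\begin{proof}
\emph{The estimate.} By Lemma \ref{lem:energy} it suffices to bound $\|h\|_\cX+|z|$. If this fails, there are solutions along a sequence $(\delta,\chi,\e)\to(\delta_N,0,0)$ with $\|h\|_\cX+|z|=1$ and $\|S\|_\cY\to0$. Then $h^\perp\to0$ in $H^m_{\rm loc}(H_\sigma)$. Along a subsequence, $z$ converges, and $Ph$ converges weakly in $H^m_{\rm loc}$ and strongly in $H^{m-1}_{\rm loc}$. By \eqref{eq:garding} the limit is nonzero. Applying $P$ to \eqref{eq:aug}, we see that it satisfies the hypotheses of Lemma \ref{lem:kernel}. This is a contradiction.

\emph{Invertibility of $\cA+\lambda_0\omega P$.} This operator is injective by Lemma \ref{lem:energy}. To prove that it is onto, fix $\eta>0$ and put $\cA_\eta=\cA+\lambda_0\omega P+\eta$. Define
\[
(h,k)_w=\sum_{j\le m}d_j\int w_j\ang{\na^jh,\na^jk}\,dX,\qquad d_0\gg d_1\gg\dots\gg d_m>0 .
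\]
By \eqref{eq:Ej}, every test function $k$ satisfies $(\cA_\eta k,k)_w\ge C^{-1}\|k\|_\cX^2+\eta(k,k)_w$. Lions' extension of the Lax--Milgram lemma \cite{Lions} gives $h$ with $\|h\|_\cX\lesssim\|S\|_\cY$ and $(h,h)_w<\infty$, such that $(\cA_\eta h-S,k)_w=0$ for all test functions $k$.

Let $g(X)$ be the pairing of $\cA_\eta h-S$ with a test function of $\xi$. Then $\int\ang X^{-3}g^2<\infty$, and $g$ solves the elliptic equation $\sum_j(-1)^jd_j\na^j\cdot(w_j\na^jg)=0$. Interior estimates on rescaled annuli give $\sum_j\int w_j|\na^jg|^2<\infty$. We may therefore test the equation with $g$, and we obtain $g=0$. Hence $\cA_\eta h=S$. A weak limit as $\eta\to0$ solves $(\cA+\lambda_0\omega P)h=S$, and averaging over $O(3)$ makes the solution invariant.

\emph{The index.} The last term in \eqref{eq:garding} is compact. So $\cA+\lambda\omega P$ has closed range and finite-dimensional kernel for each $\lambda\in[0,\lambda_0]$. This family is norm continuous, because $\omega P:\cX\to\cY$ is bounded. Its index is therefore constant \cite[Chapter IV]{Kato}, and it equals zero.

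By symmetry, $Ph(0)=0$ consists of two scalar conditions. So the operator $(h,z)\mapsto(\cA h+z_1Y_1+z_2Y_2,Ph(0))$ also has index zero. It is injective by the estimate, and hence bijective.
\end{proof}

\section{Construction of the self-similar solution}\label{sec:profile}

Fix $m\ge n+N+8$, large enough for Section \ref{sec:linear}. Fix $K$ such that $K\ge\frac65\delta\kappa_\gamma+1$ for all $\delta\in J$ and $\gamma\in[1,2]$. We let $(\delta,\chi)$ range over the rectangle $J\times[0,K\e]$. Since $1/(2-\sqrt3)=2+\sqrt3$, we have $\gamma\in(\sqrt3,2)$ on this rectangle when $N$ is large and $|J|,\e$ are small.

\subsection{The equation modulo the obstructions}
Write $k=\sm+h$, where
\[
h=\e h_1+g,\qquad h_1=-\nu^{-1}\big(\na U:\sL^{-1}\mathsf A+\na\theta\cdot\sL^{-1}\mathsf B\big).
\]
By \eqref{eq:source}, equation \eqref{eq:keq} is the special case $z=(0,G(\delta))$ of
\begin{equation}\label{eq:g}
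\cA g+z_1Y_1+z_2Y_2=-\chi\Psi-\e\cT h_1+\frac\nu\e\Gamma(h,h).
\end{equation}

\begin{lemma}\label{lem:fixed}
For small $\e$, equation \eqref{eq:g} has a solution with $Pg(0)=0$ and
\begin{equation}\label{eq:gsize}
\|g\|_\cX+\|g\|_\infty+|z|\lesssim\e .
\end{equation}
For fixed $\e$, the vector $z$ is a continuous function of $(\delta,\chi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:symbols} and \eqref{eq:Bbound},
\[
|\na^jh_1|_\sigma\lesssim\ang X^{-j},\qquad |\na^j\cT h_1|_{\sigma*}+|\na^j\Psi|_2\lesssim\omega\ang X^{-j}.
\]
Since $\omega\ang X^{-3}$ is integrable, $\|\chi\Psi+\e\cT h_1\|_\cY\lesssim\e$.

Next we use \eqref{eq:tri} and the product rule in $H^m$ on a rescaled annulus. They give
\begin{equation}\label{eq:product}
\int_{\mathcal O_R}\omega^{-1}e_{\sigma*}\big(\nu\Gamma(h,k)\big)\lesssim\int_{\mathcal O_R}e_2(h)\int_{\mathcal O_R}\omega\,e_\sigma(k).
\end{equation}
Put $\|h\|_\circ^2=\|h\|_\infty^2+\int\omega\,e_\sigma(h)$. The function $\Gamma(h,k)+\Gamma(k,h)$ is annihilated by $P$. Summing \eqref{eq:product} over dyadic $R$, we obtain
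\[
\Big\|\frac\nu\e\big(\Gamma(h,k)+\Gamma(k,h)\big)\Big\|_\cY\lesssim\e^{-1/2}\|h\|_\circ\|k\|_\circ .
\]
We have $\|h_1\|_\circ\lesssim1$ and $\|g\|_\circ\lesssim\|g\|_\cX+\|g\|_\infty$. By Proposition \ref{prop:inverse}, equation \eqref{eq:g} therefore defines a contraction on the ball $\|g\|_\cX+\|g\|_\infty\le C\e$, for any sufficiently large fixed $C$. Its Lipschitz constant is $O(\sqrt\e)$.

For continuity, take a convergent sequence of parameters. Along a subsequence, $z$ converges, and $h_1$ and $g$ converge strongly in $L^2_{\rm loc}(L^2_\xi)$ and weakly together with their derivatives. The limit of $h_1$ is the corrector for the limiting parameters, by uniqueness for $\sL$. The limit of $(g,z)$ solves the limiting equation \eqref{eq:g}. It obeys \eqref{eq:gsize} by lower semicontinuity, so it is the unique fixed point.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}
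In terms of $k$, equation \eqref{eq:g} reads
\[
\cT k+z_1Y_1+(z_2-G)Y_2=\frac\nu\e\Gamma(k,k).
\]
We evaluate it at $X=0$. By Lemma \ref{lem:family}(b), at that point $b=0$, $\theta=\nu=1$, $H=0$ and $\cB=-\chi$. Also $Y_2=0$ and $Ph=0$ there. Pairing with $(5-|\xi|^2)\sm$ removes the collision term and leaves
\[
-\div\ang{\mathsf B,h}(0)-2\chi+2z_1=0 .
\]
By parity and rotation invariance, $\ang{\mathsf B,h_1}=-4\kappa_\gamma\nu^{-1}\na\theta$. We also have $\na\theta(0)=0$ and $\div\na\theta(0)=\frac35\delta$. Finally, $\ang{\mathsf B,g}=\ang{\mathsf B,g^\perp}$, and $|\na g^\perp(0)|_2\lesssim\sqrt\e\|g\|_\cX\lesssim\e^{3/2}$. Hence
\begin{equation}\label{eq:z1}
z_1=\chi-\tfrac65\delta\kappa_\gamma\e+O(\e^{3/2}).
\end{equation}

For small $\e$, it follows that $z_1<0$ on the side $\chi=0$ of the rectangle and $z_1>0$ on the side $\chi=K\e$. Since $z_2=O(\e)$, the function $z_2-G(\delta)$ has opposite signs on the other two sides. By the Poincar\'e--Miranda theorem, there is a point at which $z_1=0$ and $z_2=G(\delta)$. At that point $F$ solves \eqref{eq:F}.

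Since $|G(\delta)|\lesssim\e$, we have $\delta\to\delta_N$. Together with \eqref{eq:z1} this proves \eqref{eq:chi}. The bound $\sup_X|h|_2\lesssim\e$ gives $\int F\,dV=(1+O(\e))a\theta^3$. Strict positivity and the pointwise estimates follow from Lemmas \ref{lem:pos} and \ref{lem:reg}.

If $F$ were a local Maxwellian, the right side of \eqref{eq:F} would vanish. At $X=V=0$ this would give $\chi F(0,0)=0$, which is false. \qed

\section{Construction of the blowup solution from localized data}\label{sec:local}

We take the profile $k=\sm+h$ of Section \ref{sec:profile}, constructed with $m+1$ in place of $m$.

\subsection{Modified profile}
Let $R_s=R_0e^s$. In this section $\zeta=\zeta_1(X/R_s)$, where $0\le\zeta_1\le1$ is smooth and radial, equals $1$ on $B_1$, and vanishes outside $B_2$. Then $(\pa_s+X\cdot\na)\zeta=0$. Following \cite{BCGJVY}, we replace the fields in \eqref{eq:k} by
\[
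\tilde U=\zeta U,\qquad \tilde\theta=\zeta\theta+(1-\zeta)R_s^{-\delta},\qquad \tilde a=\zeta a+(1-\zeta)R_s^{\chi}.
\]
For $|X|\ge2R_s$ they describe the global Maxwellian $f=(r\e)^{-1}R_0^\chi\mu(R_0^\delta v)$.

The Landau equation becomes $(\pa_s+\tilde\cT)\tilde k=\e^{-1}\tilde\nu\,\Gamma(\tilde k,\tilde k)$. Here $\tilde\cT$ is defined by \eqref{eq:keq} and \eqref{eq:B}, with $b\cdot\na$ replaced by $\pa_s+\tilde b\cdot\na$ in the coefficients of $\cB$. The bounds for $\nu$, $\na U$, $\na\theta$ and $\cB$ in \eqref{eq:symbols} and \eqref{eq:Bbound} remain true with $\omega$ replaced by $\tilde\omega=\omega+R_s^{-r}$.

Write $\tilde k=\sm+\zeta h+p$ and $\tilde\cA=\tilde\cT+\e^{-1}\tilde\nu\sL$. Then
\begin{equation}\label{eq:p}
(\pa_s+\tilde\cA)p=\frac{\tilde\nu}\e\big(\Gamma(\zeta h,p)+\Gamma(p,\zeta h)+\Gamma(p,p)\big)-\mathcal E,
\end{equation}
where the error $\mathcal E$ is supported in $R_s\le|X|\le2R_s$.

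For a small $\beta>0$, put $\Omega=(1+R_s/\ang X)^{2\beta}$ and
\begin{align*}
\mathsf N(p)^2&=\sup_s\int\Omega e_2(p)\,dX+\sup_{R\ge1}\int\!\!\int_{\mathcal O_R}\Omega e_2(p)\,dX\,ds+\iint\Omega\tilde\omega\,e_\e(p)\,dX\,ds,\\
\mathsf N_*(S)^2&=\iint\Omega\tilde\omega^{-1}e_{\e*}(S)\,dX\,ds,\qquad \mathsf N_0(p_0)^2=\int\Omega|_{s=0}\,e_2(p_0)\,dX .
\end{align*}
In $\mathcal E$ we eliminate $X\cdot\na h$ by the profile equation. Every remaining term has a coefficient of size $\omega$. Each $X$ lies in the support of $\mathcal E$ for an $s$-interval of length at most $\log2$, and $\Omega\asymp1$ there. Therefore
\begin{equation}\label{eq:error}
\mathsf N_*(\mathcal E)^2\le C_\e\int_{|X|\ge R_0}\omega\ang X^{-3}\Big(1+\sum_{j\le m+1}\ang X^{2j}|\na^jh|_\sigma^2\Big)dX\to0\qquad(R_0\to\infty).
\end{equation}

\subsection{The linear evolution}

\begin{proposition}\label{prop:evol}
Let $m$ be large. There are $\beta>0$ and a finite-dimensional space $\mathcal Z\subset C_c^\infty(\R^6)$, independent of $\e$ and $R_0$, with the following property when $\e$ is small and $R_0$ is large. For all $p_0$ and $S$ with finite norms, there are unique $z\in\mathcal Z$ and $p$ with $\mathsf N(p)<\infty$ such that
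\[
(\pa_s+\tilde\cA)p=S\quad(s>0),\qquad p(0)=p_0+z .
\]
They satisfy $\mathsf N(p)+R_0^\beta|z|\lesssim\mathsf N_0(p_0)+\mathsf N_*(S)$.
\end{proposition}

\begin{proof}
\emph{Energy estimate.} We repeat the proof of \eqref{eq:Ej} on an interval $[0,s_1]$, with weights $\Omega w_j$. The term $\pa_s$ gives the derivative of the energy. Since
\[
|(\pa_s+X\cdot\na)\log\Omega|\lesssim\beta\omega,\qquad |\na\log\Omega|\lesssim\beta\ang X^{-1},
\]
the factor $\Omega$ changes $q_j$ by $O(\beta)$, which is harmless for small $\beta$. The fields are unchanged for $|X|\le R_s$, and for $|X|\geq R_s$ the whole form $\mathcal Q_j$ is $O(R_s^{-r})$. As $\int_0^\infty R_s^{-r}ds\le R_0^{-r}$, the macroscopic terms of this size are absorbed by the supremum of the energy. We obtain
\begin{equation}\label{eq:evolE}
\mathsf N(p)^2\lesssim\mathsf N_0(p(0))^2+\mathsf N_*(S)^2+\int_0^{s_1}R_s^{2\beta}\|Pp\|^2_{H^{m-1}(B_{R_*})}\,ds,
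\end{equation}
with all norms taken on $[0,s_1]$. The Cauchy problem on a finite interval is uniquely solvable. Existence follows from the Lax--Milgram argument in Proposition \ref{prop:inverse}, applied to $e^{-\lambda s}p$ with $\lambda$ large. Uniqueness follows from \eqref{eq:evolE} and Gr\"onwall's inequality.

\emph{The Euler semigroup.} Let $\cW$ be the space of $W=PW$ with norm
\[
\|W\|_\cW^2=\sum_{j\le m-1}\int\ang X^{2j-4}|\na^jW|_2^2\,dX.
\]
The symmetric hyperbolic system $\pa_sW+P\cT_0W=0$ defines a strongly continuous semigroup on $\cW$. We apply the estimate of $\mathcal Q_j(W)$ with weights $w_j/\ang X$. The new factor adds at least $\frac12-C\omega$ to the coefficient of $|\na^jW|_2^2$. This coefficient is then at least $\frac14$ outside a fixed ball $B$, and everywhere if $j=m-1$ and $m$ is large. Hence, in an equivalent norm,
\[
\frac d{ds}\|W\|_\cW^2+\frac14\|W\|_\cW^2\le C\|W\|^2_{H^{m-2}(B)} .
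\]
The time integral of the right side over a bounded interval is the square of a compact seminorm of $W(0)$. So the essential spectral radius of the semigroup at time $s$ is at most $e^{-s/8}$ \cite{Nussbaum}. A similar result is proved in \cite[Section 4]{BCGJVY}.

We can therefore choose a small $\beta<\frac18$ for which the semigroup, multiplied by $e^{\beta s}$, has an exponential dichotomy with an unstable projection $\Pi$ of finite rank. By density, there is a space $\mathcal Z\subset C_c^\infty(\R^6)$ that $\Pi P$ maps isomorphically onto the range of $\Pi$.

\emph{Closing the estimate.} The function $W=Pp$ solves
\[
\pa_sW+P\cT_0W=\mathcal F,\qquad \mathcal F=PS+P(\cT_0-\tilde\cT)W-P\tilde\cT p^\perp .
\]
The operator $X\cdot\na$ drops out of the last two terms. Write the remaining derivatives in the form $\ang X\na$. The coefficients of $\cT_0-\tilde\cT$ then tend to zero locally as $\e\to0$ and $R_0\to\infty$. They are also $O(\tilde\omega+\ang X^{-1-\delta_N})$. So they are $o(\tilde\omega^{1/2})$ uniformly in $(s,X)$, and so are their weighted derivatives. The term with $p^\perp$ gains a factor $\sqrt\e$. Since $R_s^{2\beta}\ang X^{-1}\le\Omega$,
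\[
\|R_s^\beta\mathcal F\|_{L^2_s\cW}\lesssim\mathsf N_*(S)+o(1)\,\mathsf N(p).
\]

Suppose that $\Pi W(s_1)=0$. We solve for $\Pi W$ backward in time and for $(1-\Pi)W$ forward in time. Young's inequality gives, uniformly in $s_1$,
\[
R_0^\beta|z|+\|R_s^\beta W\|_{L^2_s\cW}\lesssim\mathsf N_0(p_0)+\|R_s^\beta\mathcal F\|_{L^2_s\cW}.
\]
Together with \eqref{eq:evolE}, this proves the asserted bound on $[0,s_1]$.

In particular the affine map $z\mapsto\Pi W(s_1)$ has injective linear part. It acts between spaces of the same finite dimension, so it has a zero. A weak limit as $s_1\to\infty$ gives a solution on $[0,\infty)$. Conversely, if $\mathsf N(p)<\infty$, then $R_s^\beta\|W\|_\cW$ is bounded. So $\Pi W$ is given by the backward Duhamel formula from $s=\infty$, and the same bound holds. This proves uniqueness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
We estimate the nonlinear terms of \eqref{eq:p} by \eqref{eq:product}, with $\tilde\omega$ in place of $\omega$. For $\Gamma(\zeta h,p)$ we use $\|h\|_\infty\lesssim\e$ and the third term of $\mathsf N$. For $\Gamma(p,\zeta h)$ we use $\int\omega e_\sigma(h)\lesssim\e^2$ and the second term of $\mathsf N$; note that $\tilde\omega\asymp\omega$ on the support of $\zeta$. For the quadratic term we use the first and third terms of $\mathsf N$, and $\Omega\ge1$. This gives
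\begin{align*}
\mathsf N_*\Big(\frac{\tilde\nu}\e\big(\Gamma(\zeta h,p)+\Gamma(p,\zeta h)\big)\Big)&\lesssim\sqrt\e\,\mathsf N(p),\\
\mathsf N_*\Big(\frac{\tilde\nu}\e\big(\Gamma(p,q)+\Gamma(q,p)\big)\Big)&\lesssim\e^{-1/2}\mathsf N(p)\mathsf N(q).
\end{align*}
Fix a small $\e$. If $R_0$ is large and $\mathsf N_0(p_0)$ is small, then \eqref{eq:error}, Proposition \ref{prop:evol} and the contraction principle give a global solution of \eqref{eq:p}. It satisfies $p(0)=p_0+z$ and
\begin{equation}\label{eq:psize}
\mathsf N(p)+|z|\lesssim\mathsf N_0(p_0)+\mathsf N_*(\mathcal E)\le\e .
\end{equation}

We now choose $p_0$. At $s=0$, the function $\sm+\zeta h=(1-\zeta)\sm+\zeta k$ is continuous and strictly positive. Cutting off $\zeta h$ at large $|\xi|$ preserves positivity, and so does a sufficiently fine mollification of the result. Thus we can take $p_0$ arbitrarily small, in $\mathsf N_0$ and locally uniformly, such that $\zeta h+p_0\in C_c^\infty(\R^6)$ and $\sm+\zeta h+p_0>0$.

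The elements of $\mathcal Z$ are supported in a fixed compact set, on which $k$ has a positive lower bound. By \eqref{eq:psize}, $z$ is as small as we wish. Hence $\tilde k(0)>0$, and the corresponding $f_{\rm in}$ has the stated properties.

By Lemmas \ref{lem:pos} and \ref{lem:reg}, $f$ is a positive classical solution. With $d=\min(1,|x|+L)$,
\begin{equation}\label{eq:point}
|f|+d\,|\na_xf|+d^{-\delta}|\na_vf|\le C_{\e,R_0}\,d^{\chi}\exp(-cd^{2\delta}|v|^2).
\end{equation}
By \eqref{eq:psize}, $|p(s,X)|_2\lesssim(\ang X/R_s)^\beta$. With the gradient bound in \eqref{eq:point}, this proves (a). The asymptotics at $x=0$ in (b) follow by dominated convergence. The upper bound in (b) follows from
\[
\int|v|^\gamma f\,dv\le Cd^{\chi-(\gamma+3)\delta}=Cd^{-r}\le\frac C{1-t}.
\]

For (c), note that $\na_vf$ is bounded. If $|x-x'|\le d(t,x)/2$, then \eqref{eq:point} gives
\[
|f(t,x,v)-f(t,x',v)|\le Cd^{\chi-1}|x-x'|\le C|x-x'|^\chi .
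\]
Otherwise both values of $f$ are at most $C|x-x'|^\chi$. This proves the $C^\chi$ bound. Since the density of $F$ is not constant, there are $X_0,V_0$ with $F(X_0,V_0)\ne F(0,V_0)$. By (a), the $C^\alpha$ norm of $f(t)$ is then at least a constant times $L^{\chi-\alpha}$ for $t$ near $1$. \qed

\appendix

\section{Positivity and pointwise estimates}

Both lemmas apply to the steady solution of Section \ref{sec:profile} and to the time-dependent solution of Section \ref{sec:local}. We denote either one by $k$ and omit tildes. In both cases $|\na^j(k-\sm)|_2\lesssim\e\ang X^{-j}$ for $j\le m-2$.

\begin{lemma}\label{lem:pos}
For small $\e$ we have $k\ge0$.
\end{lemma}

\begin{proof}
Let $k_-=\min(k,0)$. For each $X$, the part of $\{k<0\}$ in the ball $|\xi|\le C$ of \eqref{eq:diff} has measure $O(\e^2)$, by Chebyshev's inequality. H\"older's and Sobolev's inequalities give
\[
|k_-|^2_{L^2(|\xi|\le C)}\lesssim\e^{4/3}|k_-|_\sigma^2.
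\]
The operator $\Gamma$ is local in its second argument. So \eqref{eq:tri} and \eqref{eq:diff} give
\[
\ang{\Gamma(k,k),k_-}=\ang{\Gamma(\sm,k_-),k_-}+\ang{\Gamma(k-\sm,k_-),k_-}\le-C^{-1}|k_-|_\sigma^2 .
\]

We pair the equation with $\psi\ang X^{-3}k_-$ and use \eqref{eq:fried}, with $\psi$ as in Lemma \ref{lem:energy}. The term containing $X\cdot\na\psi$ has a favorable sign. Letting $R\to\infty$, we obtain in the steady case
\[
\frac1{C\e}\int\omega\ang X^{-3}|k_-|_\sigma^2\le C\int\omega\ang X^{-3}|k_-|_\sigma^2<\infty .
\]
Thus $k_-=0$. In the time-dependent case the same inequality holds after integration over $[0,s_1]$, because $k_-(0)=0$.
\end{proof}

Let $d=|x|+L$ in the steady case and $d=\min(1,|x|+L)$ in the time-dependent case. In the next lemma the constants may depend on $\e$ and $R_0$.

\begin{lemma}\label{lem:reg}
The function $f$ is a strictly positive classical solution of \eqref{eq:landau}, and
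\[
|\pa_x^\alpha\pa_v^\beta f|\le Cd^{\chi-|\alpha|+\delta|\beta|}\exp(-cd^{2\delta}|v|^2),\qquad |\alpha|+|\beta|\le m-6 .
\]
\end{lemma}

\begin{proof}
Regard $g=\sm k$ as a function of $(t,x,\xi)$. Near a given $(t,x)$, rescale $x$ by $d$ and $t$ by $d^r$. We work on a backward time interval of fixed rescaled length. In the time-dependent case we stop it at $t=0$, where the data are smooth. On this interval the equation has the form
\[
\pa_tg-\mathsf n\,Q(g,g)+\mathsf H\cdot\na_\xi g+\mathsf h\,g=-\mathsf u\cdot\na_xg .
\]
Here $\mathsf n(t,x)\asymp1$, and $\mathsf H,\mathsf h,\mathsf u$ are polynomials in $\xi$. All coefficients have bounded $x$-derivatives. For each fixed $x$ this is a parabolic equation in $(t,\xi)$, because $A[g]\ge\frac12A[\mu]$ by Lemma \ref{lem:coll}.

We know that $e^{|\xi|^2/4}\pa_x^\alpha g\in L^\infty_{t,x}L^2_\xi$ for $|\alpha|\le m-2$. We claim that for every $l$, uniformly in $x$,
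\[
\ang\xi^le^{|\xi|^2/5}\pa_x^\alpha\pa_\xi^\beta g\in L^\infty_tL^2_\xi\cap L^2_tH^1_\xi\qquad\text{if }|\alpha|+|\beta|\le m-3,
\]
on a slightly shorter interval. We argue by induction on $|\beta|$, and for fixed $|\beta|$ by induction on $|\alpha|$. At each step we apply the interior energy estimate for the differentiated equation on unit balls in $\xi$.

The right side costs one $x$-derivative, and it is controlled by the preceding step. Up to three $\xi$-derivatives of $A[\pa_x^{\alpha'}g]$ can be placed on $\Phi$. The others are placed on $\pa_x^{\alpha'}g$ and are controlled by the preceding step. So all coefficients, and hence the constants in the interior estimate, grow at most polynomially in $|\xi|$. Summing over the balls proves the claim.

Sobolev embedding in $\xi$ now gives pointwise Gaussian bounds for the derivatives of $g$ up to order $m-5$. Since $|U|/\theta$ is bounded, the stated estimate follows from the chain rule. Time derivatives are given by the equation.

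Finally, $f\ge0$ satisfies
\[
\pa_tf+v\cdot\na_xf-A[f]:\na_v^2f=2(\gamma+3)(|\cdot|^\gamma*f)f\ge0,
\]
with $A[f]$ positive definite. Suppose that $f$ vanishes at an interior point $(t,x,v)$. Bony's maximum principle \cite{Bony} propagates this zero along the directions of diffusion, so $f(t,x,\cdot)=0$. This is impossible, since the density is positive.
\end{proof}

\end{document}
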